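\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\sK}{{}^*\!K}
\newcommand{\val}[1]{\llbracket #1\rrbracket_\beta}

\begin{document}

\title{Optimal Transcendence Measures for Morphic Words\\ over an Algebraic Base}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\boldsymbol u$ be a word over a number field $K$ that is generated by a morphism of exponential growth, and let $\beta\in K$ satisfy $|\beta|>1$. We prove that $\val{\boldsymbol u}=\sum_{n\ge0}u_n\beta^{-n}$ either lies in $K$ or is an $S$-number in Mahler's classification. In the second case it is transcendental and its exponent of approximation in degree $d$ is $O(d)$, the least possible order. The morphism need not be uniform, primitive, irreducible or Pisot, and the base is unrestricted. The proof rests on a zero estimate that is uniform in the parameters of a Mahler system, obtained by reduction modulo a prime.
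\end{abstract}

\section{Introduction}

Cobham~\cite{Cob} predicted in 1968 that iterating a morphism of exponential growth never produces the digits of an irrational algebraic number. Over an integer base this was proved for uniform morphisms in~\cite{ABL} and in general in~\cite{ACG}. A conjecture of Becker~\cite[Conjecture 4.1]{AB} asks for much more in the uniform case: an irrational automatic number should be an \emph{$S$-number}. This means that Mahler's exponent $w_d$, which measures how small an integer polynomial of degree $d$ can be at the number, is $O(d)$, as it is for almost all numbers. Adamczewski and Bugeaud~\cite{AB} proved $w_d\le(2d)^{c\log 4d\,\log\log 4d}$ for automatic numbers and for certain morphic numbers. For values of Mahler functions of one variable, Adamczewski and Faverjon~\cite{AF26} recently obtained a bound that is polynomial in $d$.

Over an algebraic base $\beta$, even the dichotomy that $\val{\boldsymbol u}$ is transcendental or lies in the field generated by $\beta$ and the digits is delicate. It was proved for uniform morphisms in~\cite{AF17}. Kebis, Luca, Ouaknine, Scoones and Worrell~\cite{KLOSW} proved it for irreducible Pisot morphisms on two letters, and on larger alphabets subject to the Pisot conjecture. Seo and Steiner~\cite{SS} treat dendric words with pure discrete spectrum. Nguyen~\cite{Ng} extended the combinatorial criterion of~\cite{KLOSW} and derived measures of the same shape as in~\cite{AB}. Mahler's method in several variables~\cite{AFsev,Bre} also applies to morphic words, under admissibility and regularity assumptions on the morphism and the base.

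We prove the optimal quantitative form of the dichotomy for every morphism of exponential growth and every algebraic base. If $K$ contains $\beta$ and the digits, and $\xi=\val{\boldsymbol u}$ is not in $K$, then Theorem~\ref{thm:main} shows that $\xi$ is transcendental and
\[ w_d(\xi)\le c\,d\qquad\text{for all }d\ge1 . \]
Thus the analogue of Becker's conjecture holds throughout the range of Cobham's conjecture for exponential growth, and over all algebraic bases.

The main difficulty lies in the generality of the morphism $\varphi$. Mahler's method evaluates an auxiliary polynomial at the values in base $\beta$ of the words $\varphi^n(b)$, and a transcendence measure needs control of it for \emph{all} large $n$. Along a sparse set of $n$, those values might satisfy algebraic relations that fail at neighbouring indices. Excluding this is a problem of dynamical Mordell--Lang type. We do not solve that problem, but show that such relations are harmless. Proposition~\ref{prop:linear} says that along any subsequence, an exceptionally good algebraic approximation to $\xi$ depends \emph{linearly} on those values. The subsequence therefore matters only through a point of a Grassmannian. Such a point can always be reduced modulo a prime fixed in advance, and we show that its reduction is periodic with bounded period. This gives the uniform zero estimate of Theorem~\ref{thm:zero}.

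Several ingredients have precedents. The functional equations go back to Cobham~\cite{Cob}. Treating the values of the iterates as further variables is in the spirit of~\cite{AFsev}, and Lemma~\ref{lem:locus}(d) plays the role of the regularity theorem in~\cite{Bre}. Comparing an approximation with its transform under the functional equation is a standard source of zero estimates~\cite{Ni}. The choice of a reduction on which the dynamics acts as Frobenius follows Borisov and Sapir~\cite{BS}. Lemma~\ref{lem:periodic} is an elementary relative of the results on canonical height zero in~\cite{CH}. Ultrapowers were used to pass between number fields and function fields by Robinson and Roquette~\cite{RR}.

\section{Preliminaries}

\subsection{Morphic Sequences}

Let $\Sigma$ be a finite alphabet and $\varphi:\Sigma^+\to\Sigma^+$ a morphism such that $\varphi(0)$ begins with the letter $0$. We assume that $\varphi$ has \emph{exponential growth}, that is, $|\varphi^n(0)|$ grows exponentially. Let $\boldsymbol v=v_0v_1\cdots$ be the limit of the words $\varphi^n(0)$, and discard the letters that do not occur in it. Given a number field $K\subset\mathbb C$ and a map $\tau:\Sigma\to K$, we say that $\boldsymbol u=\tau(\boldsymbol v)$ is \emph{generated} by $\varphi$. For a finite or infinite word $x$ over $K$ put $\val{x}:=\sum_i x_i\beta^{-i}$.

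Consider the set consisting of $1$ and the non-zero eigenvalues of the incidence matrix of $\varphi$. After replacing $\varphi$ by a power, no quotient of two distinct elements of this set is a root of unity. By the Perron--Frobenius theorem, the spectral radius $\lambda>1$ is then the only eigenvalue of maximal modulus.

Throughout, $c$ denotes a positive constant that depends only on $\varphi,\tau,K,\beta$ and may change from one occurrence to the next.

\subsection{Number Theory}

Write $h_W$ for the absolute logarithmic affine Weil height of a tuple of algebraic numbers. Liouville's inequality states that $\bigl|\log|x|\bigr|\le[\Q(x):\Q]\,h_W(x)$ for $x\ne0$.

For $\xi\in\mathbb C$, let $w_d(\xi)$ be the supremum of those $w$ for which $0<|P(\xi)|\le H(P)^{-w}$ holds for infinitely many $P\in\Z[X]$ of degree at most $d$. Here $H(P)$ is the largest modulus of a coefficient. A transcendental $\xi$ always has $w_d(\xi)\ge(d-1)/2$, and it is an \emph{$S$-number} if $w_d(\xi)=O(d)$. In computing $w_d(\xi)$ one may restrict to irreducible $P$, and such a polynomial has a root $\alpha$ with $|\xi-\alpha|\ll|P(\xi)|H(P)^{d-2}$; see~\cite[Chapter 3 and Appendix A]{Bug}. Hence a transcendental $\xi$ is an $S$-number if, for every $d$,
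\begin{equation}\label{eq:measure}
 |\xi-\alpha|\ge\exp\bigl(-c\,d^2h_W(\alpha)\bigr)\quad\text{for all but finitely many $\alpha$ of degree $d$.}
\end{equation}

We use three further classical results.
\begin{itemize}
\item (Christol, Salon~\cite{AS,Sal}.) If a power series in $\mathbb F_q[[X_1,\dots,X_\rho]]$ is algebraic over $\mathbb F_q(X_1,\dots,X_\rho)$, then its array of coefficients is $p$-automatic, where $p$ is the characteristic.
\item (Cobham~\cite{AS}.) A sequence that is automatic in two multiplicatively independent bases is eventually periodic.
\item (Covers of a torus.) Let $k$ be algebraically closed of characteristic $0$. A finite extension of $k(X_1,\dots,X_\rho)$ that is unramified at every prime element of $k[X_1^{\pm1},\dots,X_\rho^{\pm1}]$ lies in $k(X_1^{1/n},\dots,X_\rho^{1/n})$ for some $n$.
\end{itemize}

\subsection{Function Fields}

For a field $k$, let $k[t^\R]$ be the ring of polynomials in $t$ with real exponents and $k(t^\R)$ its fraction field. We embed the latter in the field of Hahn series with real exponents over $\overline k$, which is algebraically closed. The valuation $\nu$ of a series is its least exponent. For a vector, a matrix or a polynomial in further variables, $\nu$ is the minimum over the coefficients.

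The \emph{width} of an element of $k[t^\R]$ is the difference between its largest and least exponents. If $\Gamma\subset\R$ is a finitely generated group, then $k[t^\Gamma]$ is a Laurent polynomial ring. Consider the following valuations: the least exponent, minus the largest exponent, and $\mathrm{width}(g)\,\mathrm{ord}_g$ for each prime $g$ of this ring. They sum to zero, and so define Weil heights on the algebraic closure of $k(t^\Gamma)$. These heights do not change when $k$ or $\Gamma$ is enlarged.

We write $h$ for the affine height of a vector or matrix. The height of a polynomial or a subspace is the projective height of its coefficient vector or Pl\"ucker vector. For coprime elements of $k[t^\R]$, the projective height is the length of the shortest interval containing all their exponents. We use freely that heights are subadditive for sums and products of matrices, additive for products of polynomials, and equal on conjugates. If $x\neq0$ is separable of degree $e$ over $k(t^\R)$, then
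\begin{equation}\label{eq:ffL}
 \sum_{x'\text{ conjugate to }x}\max(0,\nu(x'))\le e\,h(x).
\end{equation}
An \emph{echelon matrix} for a subspace $W$ is a matrix whose columns form a basis of $W$ and some of whose rows form an identity matrix. Its entries are ratios of Pl\"ucker coordinates, so its height is at most $h(W)$.

Given a basis $\gamma_1,\dots,\gamma_\rho$ of $\Gamma$ with $\gamma_1>0$, an integer $J$ and an interval $I$, put
\[ \Omega(J,I):=\Bigl\{\textstyle\sum_i m_i\gamma_i\in I \;:\; m_i\in\Z,\ |m_2|,\dots,|m_\rho|\le J\Bigr\}. \]
Each choice of $m_2,\dots,m_\rho$ contributes $|I|/\gamma_1$ elements, with an error of at most $1$. Letting $J$ grow gives the count of unknowns and equations familiar from one variable.

\begin{lemma}\label{lem:siegel}
Let $(a_{ij})$ be a matrix over $k(t^\R)$ with $\nu(a_{ij})\ge0$, and let $L_j,M_i>0$ satisfy $\sum_jL_j>\sum_iM_i$. Then there are $x_j\in k[t^\R]$, not all zero, with exponents in $[0,L_j)$, such that $\nu(\sum_ja_{ij}x_j)\ge M_i$ for all $i$.
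\end{lemma}
\begin{proof}
The expansion of $a_{ij}$ has finitely many exponents below $M_i$. Choose $\Gamma\neq0$ containing them all. Dividing $\gamma_1$ by an integer, we may make it as small as we wish. Choose $J_0$ so that these exponents lie in $\Omega(J_0,[0,\infty))$. If $x_j$ is supported on $\Omega(J,[0,L_j))$, then the $i$th condition amounts to at most $|\Omega(J+J_0,[0,M_i))|$ linear equations over $k$. For $\gamma_1$ small and $J$ large, the unknowns outnumber the equations.
\end{proof}

\section{The Mahler System of a Morphic Word}

We attach to $\varphi$ a field generated by the sequences $\beta^{|\varphi^n(b)|}$, and a system of linear difference equations over that field. Two examples show what this field can look like.

\subsection{Two Examples}

For the Tribonacci morphism $0\mapsto01$, $1\mapsto02$, $2\mapsto0$, every non-zero integer combination of the lengths $|\varphi^n(b)|$ has order of magnitude $\lambda^n$. Every non-constant monomial in the sequences $\beta^{|\varphi^n(b)|}$ is therefore very large or very small.

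For the primitive morphism $0\mapsto0001$, $1\mapsto001111$ we have $\lambda=5$, but
\[ 2|\varphi^n(0)|-|\varphi^n(1)|=2^n . \]
At scale $5^n$ the monomial $\beta^{2^n}$ has negligible height, so it behaves as a constant although it varies with $n$. For other morphisms such slow exponents oscillate or grow polynomially. Our estimates must be uniform in all the constants that arise in this way.

\subsection{Definition of the System}

We identify sequences that agree for all large $n$, and write $\sigma$ for the shift $(\sigma y)(n)=y(n+1)$. For $x\in\Sigma^*$ let $l_x$ be the sequence $n\mapsto|\varphi^n(x)|$. Let $\Lambda$ be the group generated by the $l_x$ and the constant sequence $1$. It is finitely generated, and $\sigma$ maps it injectively to itself.

By the Skolem--Mahler--Lech theorem, a non-constant $l\in\Lambda$ takes each value finitely often, so $|l(n)|\to\infty$. Every letter occurs in $\boldsymbol v$, so $l(n)=O(l_0(n))$. Comparing leading coefficients of $\lambda^n$, we see that the \emph{weight}
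\[ \gamma(l):=\lim_{n\to\infty} l(n)/l_0(n) \]
exists, lies in $\Q(\lambda)$, and satisfies $\gamma(\sigma l)=\lambda\gamma(l)$. From now on $\Gamma:=\gamma(\Lambda)$. Its rank $\rho$ is the degree of $\lambda$.

Let $A$ be the ring of sequences $K[\beta^{l}:l\in\Lambda]$. In a combination of monomials whose exponents are distinct modulo constants, one term dominates for each large $n$. Hence $A$ is a Laurent polynomial ring, and its fraction field $F$ is a field of sequences. Let $k_0$ be the subfield generated over $K$ by the monomials of weight zero. A section of $\Lambda\to\Gamma$ identifies $F$ with $k_0(t^\Gamma)$, in such a way that $\nu(\beta^{-l})=\gamma(l)$. We have $\nu(\sigma y)=\lambda\nu(y)$, so $\sigma$ extends to the completion $\widehat F$.

Define a row $B$ over $\widehat F$, a column $V$ of sequences, and a matrix $\mathbf M$ over $A$ by
\[ B_b:=\sum_{i\,:\,v_i=b}\beta^{-l_{v_0\cdots v_{i-1}}},\qquad
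 V_b(n):=\val{\tau(\varphi^n(b))},\qquad
 \mathbf M_{ab}:=\sum_{\varphi(a)=xby}\beta^{-l_x}. \]
The series $B_b$ converge because the prefix $\varphi^j(0)$ has weight $\lambda^j$. The identities $\boldsymbol v=\varphi(\boldsymbol v)$ and $\varphi^{n+1}(a)=\varphi^n(\varphi(a))$ give, with $\xi:=\val{\boldsymbol u}$,
\begin{equation}\label{eq:BV}
 B=(\sigma B)\mathbf M,\qquad \sigma V=\mathbf MV,\qquad \xi=BV .
\end{equation}
In the last identity, truncating $B$ at weight $M$ makes an error of at most $|\beta|^{-(M-o(1))l_0(n)}$.

Let $U$ be the $F$-span of $1$ and the $B_b$. Choose a basis $1,f_1,\dots,f_r$ of $U$ with the $f_i$ among the $B_b$, and put $f=(f_1,\dots,f_r)$. By~\eqref{eq:BV}, $U$ is contained in the span of $1,\sigma f_1,\dots,\sigma f_r$, so these elements also form a basis of $U$. Write $B=p_0+fP$, with $p_0$ and $P$ over $F$, and put $Y_0:=p_0V$ and $Y:=PV$. Comparing coefficients in~\eqref{eq:BV}, we obtain $C\in\mathrm{GL}_r(F)$ and $a\in F^r$ such that
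\begin{equation}\label{eq:system}
 \sigma f=fC^{-1}+a,\qquad \sigma Y=CY,\qquad Y_0=\sigma Y_0+a\,\sigma Y,\qquad \xi=Y_0+fY .
\end{equation}
The sequences $Y_0$ and $Y$ have entries in $K$ of Weil height $O(l_0(n))$. If $Y(n)=0$ for infinitely many $n$, then $Y=0$, the sequence $Y_0$ is constant, and $\xi=Y_0$. Therefore
\begin{equation}\label{eq:nonzero}
 \xi\notin K\quad\Longrightarrow\quad Y(n)\ne0\text{ for all large }n .
\end{equation}

\subsection{Flat Subspaces}

Put $\Lambda^\flat:=\bigcup_j\sigma^{-j}\Lambda$ and $F^\flat:=\bigcup_j\sigma^{-j}F$. A \emph{realisation} is an embedding of $F^\flat$ into a field $E=k(t^\R)$ that maps $K$ into $k$ and each $\beta^{-l}$ to $\omega_lt^{\gamma(l)}$ with $\omega_l\in k^\times$. It identifies $f$ with a row of Hahn series. The matrices
\[ C_j:=(\sigma^{-1}C)(\sigma^{-2}C)\cdots(\sigma^{-j}C) \]
satisfy $Y=C_j\,\sigma^{-j}Y$. In any realisation $h(\sigma^{-i}C)\le c\lambda^{-i}$, so $h(C_j)\le c$ for all $j$.

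\begin{definition}
Given a realisation, a subspace $W\subseteq E^r$ is \emph{flat} if $h(C_j^{-1}W)\to0$ as $j\to\infty$.
\end{definition}

Since $h(C_j)\le c$, every flat subspace has height at most $c$.

\section{A Uniform Zero Estimate}

This section proves the following theorem. The essential point is that its constant depends neither on the realisation nor on the subspace.

\begin{theorem}\label{thm:zero}
Let $w$ be an echelon matrix for a non-zero flat subspace $W\subseteq E^r$. If the row vector $b$ is algebraic of degree $e$ over $E$, then
\[ \nu(fw-b)\le c\,e^2\,(h(b)+1). \]
\end{theorem}

We first reduce the system modulo a prime in such a way that it does not degenerate. We then show that the reductions of flat subspaces have bounded period.

\subsection{Reduction Modulo a Prime}

Let $\mathfrak p$ be a prime of $K$, of residue characteristic $p$, at which $\beta$ is a unit. Let $Q$ be a power of the cardinality of its residue field. Suppose that $\chi:\Lambda\to\Fp^\times$ is a character with
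\begin{equation}\label{eq:chi}
 \chi(1)=\beta^{-1}\bmod\mathfrak p,\qquad \chi(\sigma l)=\chi(l)^Q .
\end{equation}
The second condition extends $\chi$ to $\Lambda^\flat$. Reducing coefficients modulo $\mathfrak p$ and sending $\beta^{-l}$ to $\chi(l)t^{\gamma(l)}$ defines a ring homomorphism
\[ \mathcal O_{K,\mathfrak p}[\beta^l:l\in\Lambda^\flat]\longrightarrow E_p:=\Fp(t^\R),\qquad y\mapsto\bar y . \]
We call it a \emph{reduction}. It extends to the series $B_b$ and to fractions whose denominators have non-zero reduction. It turns $\sigma$ into the automorphism $\bar\sigma:xt^s\mapsto x^Qt^{\lambda s}$ $(x\in\Fp)$.

\begin{lemma}\label{lem:reduction}
There is a reduction, defined on the entries of $C$, $C^{-1}$ and $a$, such that no non-trivial $E_p$-linear combination of $\bar f_1,\dots,\bar f_r$ is algebraic over $E_p$.
\end{lemma}
\begin{proof}
\emph{Step 1: given $0\ne\Delta\in A$, for almost all $\mathfrak p$ there is a reduction with $\bar\Delta\ne0$.}
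Write $\Delta$ with exponents that are distinct modulo constants. Take $\mathfrak p$ such that $\beta$ and the coefficients of $\Delta$ are units and $p$ does not divide the determinant of $\sigma$ on $\Lambda$. The group $G=\Lambda/(\sigma-Q)\Lambda$ is then finite, of order prime to $p$.

For large $Q$ the map $\sigma-Q$ is injective on $\Lambda/\Z$, and the non-zero vectors in its image have norm $\gg Q$. Hence $1$ has order $Q-1$ in $G$, and the exponents of $\Delta$ are distinct in $G/\langle1\rangle$. By the first fact, some character of $G$ satisfies~\eqref{eq:chi}. By the second and the linear independence of characters, twisting it by a suitable character of $G/\langle1\rangle$ gives $\bar\Delta\ne0$.

\emph{Step 2: for suitable $\Delta$, the series $1,\bar f_1,\dots,\bar f_r$ are linearly independent over $E_p$.}
Put $f^+=(1,f)$, so that $\sigma f^+=f^+C^+$ with $C^+\in\mathrm{GL}_{r+1}(F)$. We include in $\Delta$ a common denominator of the entries of $C^+$ and its inverse.

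The space $\mathcal R$ of relations among the entries of $\bar f^+$ satisfies $\bar C^+\bar\sigma\mathcal R=\mathcal R$. So $\lambda h(\mathcal R)\le h(\mathcal R)+c$, and $h(\mathcal R)\le c_0$ for a constant $c_0$ independent of the reduction. Separating exponents by their cosets modulo $\Gamma$ shows that $\mathcal R$ is defined over $\Fp(t^\Gamma)$. If $\mathcal R\neq0$, it therefore contains a vector $x$ with exponents in $\Gamma\cap[0,c_0]$ and $\nu(x)=0$.

Put $L=c_0+\gamma_1$. Let $x'\in k_0[t^\Gamma]^{r+1}$ be non-zero with exponents in $[0,L]$, and put $y=f^+x'\ne0$. The elements $y,\sigma y,\dots,\sigma^{r+1}y$ of $U$ have coordinates of bounded height, so they satisfy a linear relation of bounded height. Two terms of this relation have the same valuation. Since $\nu(\sigma^iy)=\lambda^i\nu(y)$, it follows that $\nu(y)<M$ for a constant $M$ independent of $x'$.

Let the exponents of $f^+$ below $M$ lie in $\Omega(J_0,[0,M))$. Choose $J$ so large that
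\[ \Omega':=\Omega(J+J_0,[0,M))\setminus\Omega(J-J_0,[0,M)) \]
has fewer than $(2J+1)^{\rho-1}$ elements. We have shown that $x'\mapsto f^+x'\bmod t^M$ is injective on vectors supported on $\Omega(J,[0,L])$. We include a non-zero maximal minor of this map in $\Delta$, so that it remains injective after reduction.

Suppose now that the relation $x$ exists. For each of the $(2J+1)^{\rho-1}$ elements $s\in\Omega(J,[0,\gamma_1))$, form $x_s$ by deleting from $t^sx$ the terms with exponents outside $\Omega(J,[0,L])$. Then $\nu(x_s)=s$, so the $x_s$ are linearly independent over $\Fp$. The deleted terms contribute nothing to $\bar f^+t^sx=0$ at exponents in $\Omega(J-J_0,[0,M))$. Hence every $\bar f^+x_s\bmod t^M$ is supported on $\Omega'$, which contradicts injectivity.

\emph{Step 3: an algebraic combination with coefficients in $F_p:=\Fp(t^\Gamma)$ lies in $F_p$.}
Clearing denominators, consider an algebraic series $y=\sum_ix_i\bar f_i$, where the $x_i\in\Fp[t^\Gamma]$ have non-negative exponents. All the coefficients involved lie in one finite field $\mathbb F_q$.

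Suppose first that $\lambda$ is an integer, so that $y$ is a power series in the single variable $t^{\gamma_1}$. Consider the combinations of the $\bar B_b$ and their conjugates over $\mathbb F_p$, with multipliers in $\mathbb F_q[t^{\gamma_1}]$ of degree at most $n$. This set is finite. For large $n$, the identity $\bar B=(\bar\sigma\bar B)\bar{\mathbf M}$ shows that it is closed under extracting the coefficients along a residue class modulo $\lambda$. Hence $y$ is $\lambda$-automatic. It is $p$-automatic by Christol's theorem, and $p\nmid\lambda$ because $\lambda$ is an eigenvalue of $\sigma$ on $\Lambda$. By Cobham's theorem, $y\in F_p$.

Suppose next that $\lambda$ is irrational. A non-empty prefix of $\boldsymbol v$ has the form $\varphi^j(z_j)\cdots\varphi(z_1)z_0$, where the words $z_i$ have bounded length and $z_j$ begins with $0$. Its weight is at least $\lambda^j$. The images of this weight under the non-identity embeddings of $\Q(\lambda)$ are $o(\lambda^j)$. Consequently the exponents $s$ of $y$ satisfy
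\begin{equation}\label{eq:ray}
 s'=o(s)\quad(s\to\infty)\qquad\text{for every non-identity embedding }s\mapsto s' .
\end{equation}
Their directions in $\Gamma\otimes\R$ thus tend to a single ray. Choose a basis of $\Gamma\otimes\Q$ consisting of positive numbers, whose open cone contains this ray and whose lattice contains $\Gamma$. After multiplication by a monomial, $y$ is an algebraic power series in the corresponding $\rho$ variables. By Salon's theorem its support is $p$-automatic. If the support were infinite, the pumping lemma would give exponents $s_0+p^{in}s_1$ $(n\ge0)$, with $i\ge1$ and $0\neq s_1\in\Q(\lambda)$. This contradicts~\eqref{eq:ray}. So $y$ is a polynomial.

\emph{Step 4: extension of scalars.}
Let $F'$ be the algebraic closure of $F_p$ in its completion $\widehat F_p$. By Steps 2 and 3, the $\bar f_i$ are $F_p$-linearly independent modulo $F'$. The fields $\widehat F_p$ and $E_p$ are linearly disjoint over $F_p$, as one sees by separating cosets of $\Gamma$. Since $E_p$ is perfect, $\widehat F_p/F_p$ is separable. So $\widehat F_p/F'$ is regular, and hence so is $\widehat F_pE_p/F'E_p$. An algebraic $E_p$-combination of the $\bar f_i$ therefore lies in $F'E_p=F'\otimes_{F_p}E_p$, and must be trivial.
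\end{proof}

We fix such a reduction once and for all. Choose $n_0\ge1$ such that the map $x\mapsto x^{Q^{n_0}}$ fixes $\chi(\Lambda)$, and put $\mu=\lambda^{n_0}$. On all reduced elements, $\bar\sigma^{n_0}$ agrees with the $\Fp$-linear automorphism $T:t^s\mapsto t^{\mu s}$ of the Hahn field. This automorphism multiplies valuations and heights by $\mu$.

Let $\mathbf C$ be the reduction of $(\sigma^{n_0-1}C)\cdots(\sigma C)C$, and define $\Theta x:=\mathbf C^{-1}Tx$ for $x\in E_p^r$. By~\eqref{eq:system} there is a fixed row $\mathbf a$ over $E_p$ such that
\begin{equation}\label{eq:Theta}
 T(\bar fx)=\bar f\,\Theta x+\mathbf a\,Tx,\qquad \Theta^jx=T^j\bigl(\bar C_{jn_0}^{-1}x\bigr).
\end{equation}

\subsection{Periodicity of Subspaces}

\begin{lemma}\label{lem:periodic}
There is $N\ge1$ such that $\Theta^NW=W$ for every subspace $W\subseteq E_p^r$ with $h(\Theta^jW)=o(\mu^j)$.
\end{lemma}
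\begin{proof}
Passing to exterior powers, it suffices to treat lines in a space $E_p^n$ on which $\Theta$ acts by a formula of the same form. Call a tuple of non-zero vectors \emph{null} if the concatenation of their images under $\Theta^j$ has projective height $o(\mu^j)$. For null vectors write $x\sim x'$ if the pair $(x,x')$ is null. This relation is transitive, as one sees by normalising a coordinate of the middle vector to $1$. Each equivalence class, together with $0$, is a vector space over $\Fp$. Multiplication by an element of $E_p^\times$ permutes the classes, and so does $\Theta$.

We make two observations. First, if $x\sim gx$ with $g\in E_p$, then $\mu^jh(g)=h(T^jg)=o(\mu^j)$, so $g\in\Fp$. Second, let $\sum g_ix_i=0$ be a minimal linear relation among null vectors. Then the $g_ix_i$ are all equivalent. Indeed, scale each $\Theta^jx_i$ to have a coordinate equal to $1$. The relation among the scaled vectors is unique up to a scalar, and has projective height $o(\mu^j)$ by Cramer's rule.

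It follows that a minimal relation within one class is proportional to a relation over $\Fp$. So each class has dimension at most $n$. It also follows that vectors from pairwise non-proportional classes are linearly independent. So there are at most $n$ classes up to proportionality.

For each class $\mathcal H$ in a set of representatives, we thus have $\Theta^{n!}\mathcal H=g\mathcal H$ for some $g\in E_p^\times$. The map $g^{-1}\Theta^{n!}$ is an automorphism of a finite-dimensional vector space over $\Fp$, so it has finite order. Hence a single power of $\Theta$ fixes every null line.
\end{proof}

\subsection{Proof of the Zero Estimate}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
We may assume that $k$ is algebraically closed. The reduction of the elements of weight zero extends to a place of $k$ with residue field $\Fp$. Let $U_1\subset k^\times$ be the group of units with residue $1$. The map $l\mapsto\chi(l)/\omega_l\in k^\times/U_1$ factors through $\gamma(\Lambda^\flat)$. Since $U_1$ and $k^\times$ are divisible, it comes from a homomorphism $\R\to k^\times$. Rescaling the monomials $t^s$ by this homomorphism, we may assume that $\omega_l$ is a unit with residue $\chi(l)$. Applying the place to coefficients now extends our fixed reduction.

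Write the Pl\"ucker vector of a subspace with coprime entries in $k[t^\R]$, and scale it so that all coefficients are integral and one is a unit. Reducing it gives a subspace of $E_p^r$ of the same dimension and no larger height. This operation commutes with the matrices $C_j$. By flatness,~\eqref{eq:Theta} and Lemma~\ref{lem:periodic}, we have $\Theta^N\bar W=\bar W$.

Changing the echelon matrix alters $h(b)$ and $\nu(fw-b)$ by at most $c$. We may therefore assume that $w=w'/\delta$, where $w'$ and $\delta$ have integral coefficients and exponents in $[0,c]$, and $\bar\delta\ne0$. Put $g=fw$ and $\bar g=\bar f\bar w$. Both have valuation at least $-c$.

\emph{The estimate in characteristic $p$.}
For a row $x$ that is algebraic over $E_p$, put $\epsilon(x)=\max(0,\nu(x-\bar g))$. This is finite by Lemma~\ref{lem:reduction}. We claim that a conjugacy class $O$ of rows of height $h(O)$ satisfies
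\begin{equation}\label{eq:charp}
 \sum_{x\in O}\epsilon(x)\le c\,|O|^2\,(h(O)+1).
\end{equation}
Since $\Theta^N\bar W=\bar W$, equation~\eqref{eq:Theta} gives $T^N\bar g=\bar gG+g'$, where $G$ is invertible and $G,g'$ are defined over $E_p$ with height at most $c$. The map $\Psi x:=(T^Nx-g')G^{-1}$ fixes $\bar g$ and permutes conjugacy classes. It satisfies
\[ \epsilon(\Psi x)\ge\mu^N\epsilon(x)-c,\qquad h(\Psi x)\le\mu^Nh(x)+c . \]
If $\Psi O=O$, the first inequality bounds the maximum of $\epsilon$ on $O$ by a constant. Otherwise $O$ and $\Psi O$ are disjoint. On each Galois orbit of pairs $(x,x')\in O\times\Psi O$, apply~\eqref{eq:ffL} to a non-zero coordinate of $x-x'$. We obtain
\[ \min\Bigl(\sum_{x\in O}\epsilon(x),\sum_{x'\in\Psi O}\epsilon(x')\Bigr)
 \le\sum_{x,x'}\min(\epsilon(x),\epsilon(x'))\le|O|^2\bigl(h(O)+h(\Psi O)\bigr). \]
In both cases~\eqref{eq:charp} follows.

\emph{Reduction of $b$.}
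Put $H=e\,h(b)$, and let $M\le\nu(g-b)$ be a real number. With $X$ a column of variables, the form $\prod_{b'}(X_0-b'X)$, taken over the conjugates $b'$ of $b$, has height $H$. Scale it to a form $\Phi$ over $k[t^\R]$ with exponents in $[0,H]$, with $\nu(\Phi)=0$, with integral coefficients, and with $\bar\Phi\ne0$.

The factor belonging to $b$ gives $\nu(\Phi(gX,X))\ge M-ce$. The polynomial
\[ \Phi(fw'X,\delta X)=\delta^e\,\Phi(gX,X) \]
has integral coefficients. Reducing it, and using $\nu(\bar\delta)\le c$ and $\nu(\bar\Phi)\le H$, we get
\begin{equation}\label{eq:reduced}
 \nu\bigl(\bar\Phi(\bar gX,X)\bigr)-\nu(\bar\Phi)\ge M-ce-H .
\end{equation}
Being the reduction of a product of linear forms, $\bar\Phi$ is a product of $e$ linear forms over the algebraic closure of $E_p$. A factor without $X_0$ contributes nothing to the left side of~\eqref{eq:reduced}. A factor $X_0-xX$ contributes $\nu(\bar g-x)-\min(0,\nu(x))\le\epsilon(x)+c$. The rows $x$ that occur form a union of conjugacy classes, with multiplicities. There are at most $e$ of them, and their heights sum to at most $H$. So~\eqref{eq:charp} gives $M\le c\,e(H+e)$, as required.
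\end{proof}

\section{Good Approximations Are Linear}

We now convert an algebraic approximation to $\xi$ into an algebraic approximation to $fw$ for some flat subspace.

\subsection{The Limit Field}

Fix $d\ge1$, integers $n_i\to\infty$, algebraic numbers $\alpha_i$ of degree at most $d$ over $K$, and a non-principal ultrafilter on the indices $i$. We work in the ultrapower of $\mathbb C$, which contains the ultrapower $\sK$ of $K$ and the element $\alpha=(\alpha_i)$. Taking limits along the ultrafilter, put
\[ \nu(x):=\lim\frac{-\log|x_i|}{l_0(n_i)\log|\beta|},\qquad \|x\|:=\lim\frac{h_W(x_i)}{l_0(n_i)\,h_W(\beta)} . \]
The \emph{size} $\|x\|$ is defined for tuples over $\sK(\alpha)$. The elements of finite size form a field on which $\nu$ is a valuation. By Liouville's inequality there is $\kappa\ge1$, depending only on $K$ and $\beta$, such that for $x\neq0$
\begin{equation}\label{eq:L}
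 |\nu(x)|\le\kappa\|x\|\quad(x\in\sK),\qquad\qquad|\nu(x)|\le\kappa d\,\|x\|\quad(x\in\sK(\alpha)).
\end{equation}

Let $k\subset\sK$ be the field of elements of size $0$. It is algebraically closed in $\sK$. Consider the hyperintegers $(m_i)$ that are divisible by every positive integer and for which $s=\lim m_i/l_0(n_i)$ is finite. They form a $\Q$-vector space, which $s$ maps onto $\R$. Choose a linear section and put $t^s:=(\beta^{-m_i})$.

Since $\nu(t^s)=s$, we obtain a subfield $E=k(t^\R)$ of $\sK$ on which $\nu$ has its earlier meaning. A tuple of polynomials with exponents in $[0,L]$ has size at most $L$. Evaluating sequences at $(n_i)$ is a realisation $F^\flat\to E$. In the same way we regard $Y_0$ and the entries of $\sigma^{-j}Y$ as elements of $\sK$.

\begin{lemma}\label{lem:key}
For all $s,n\geq1$ there is $c_{s,n}$ with the following property. Let $\eta>0$, let $x\in(\sK)^s$ have size at most $\eta$, and let $P\in E[X_1,\dots,X_s]$ be non-zero of degree at most $n$. If $\nu(P(x))\ge\nu(P)+c_{s,n}\eta$, then some non-zero polynomial over $E$ of height at most $c_{s,n}\eta$ vanishes at $x$.
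\end{lemma}
\begin{proof}
Normalise so that $\nu(P)=0$. Put $\varepsilon=1/(2\kappa)$ and choose $J$ with $\binom{J-n+s}{s}>(1-\varepsilon)\binom{J+s}{s}$. Put $c_{s,n}=5\kappa J$ and $L=c_{s,n}\eta$.

By Lemma~\ref{lem:siegel} there are polynomials $R$ and $S$, not both zero, with $\nu(R-PS)\ge L$. Here $R$ has degree at most $J$ and exponents of $t$ in $[0,\varepsilon L)$, while $S$ has degree at most $J-n$ and exponents in $[0,L)$. If $S\ne0$ then $\nu(PS)=\nu(S)<L$, so in every case $R\ne0$. Now
\[ \nu(R(x))\ge L-\kappa J\eta>\kappa(\varepsilon L+J\eta)\ge\kappa\|R(x)\| , \]
and~\eqref{eq:L} gives $R(x)=0$.
\end{proof}

\subsection{The Locus of the Values}

Assume that $\xi\notin K$, so that $Y\ne0$ by~\eqref{eq:nonzero}. Let $Z$ be the smallest algebraic set defined over $E$ that contains $Y$, and let $W\subseteq E^r$ be its linear span. Then $m:=\dim W\ge1$.

For $j\ge0$, the vector $x=\sigma^{-j}Y=C_j^{-1}Y$ has size at most $\eta:=c\lambda^{-j}$. Its locus $Z_j=C_j^{-1}Z$ has the same degree $\delta$ and the same Hilbert function as $Z$, and $E(x)=E(Y)$. We have no control over $\delta$. This will not matter, because $\delta$ enters only through terms $O(\eta)$. Here and below, \emph{the constant in $O(\eta)$ may depend on anything except $j$}.

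Choose a transcendence basis $z=(z_1,\dots,z_s)$ of $E(x)/E$ among the coordinates of $x$; it may be empty. The derivations $\partial/\partial z_i$ extend to all algebraic extensions of $E(z)$. We write $\partial^I$ for their products.

\begin{lemma}\label{lem:locus}
\leavevmode
\begin{enumerate}
\item[(a)] For non-zero $P\in E[X_1,\dots,X_s]$ of bounded degree, $\nu(P(z))=\nu(P)+O(\eta)$.
\item[(b)] For bounded $I$ we have $\|\partial^Ix\|=O(\eta)$. The points of height $O(\eta)$ whose coordinates have degree at most $\delta$ over $E$ are Zariski dense in $Z_j$. We call them \emph{small points}.
\item[(c)] The subspace $W$ is flat.
\item[(d)] The field $E$ is algebraically closed in $E(x)$.
\item[(e)] If $\theta\in\sK(\alpha)$ is algebraic over $E(x)$ and does not depend on $j$, then $\nu(\partial^I\theta)\ge\nu(\theta)-O(\eta)$ for bounded $I$.
\end{enumerate}
\end{lemma}
\begin{proof}
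(a) The lower bound follows from~\eqref{eq:L}. The upper bound follows from Lemma~\ref{lem:key}, since no non-zero polynomial vanishes at $z$.

(b) Each coordinate $x_i$ outside $z$ satisfies an irreducible equation $P_i(z,x_i)=0$ of degree at most $\delta$. Lemma~\ref{lem:key} provides a non-zero multiple of $P_i$ of height $O(\eta)$, so $P_i$ has height $O(\eta)$. Implicit differentiation gives the first assertion. For the second, take the points of $Z_j$ at which $z$ has integer values and no $P_i(z,\cdot)$ vanishes identically.

(c) The space $C_j^{-1}W$ is spanned by $m$ small points, so it has height $O(\eta)$.

(d) Let $\theta\in E(x)$ be algebraic over $E$. Take a finitely generated $\Gamma'\subset\R$ such that $\theta$ is algebraic over $\overline k(t^{\Gamma'})$. Suppose that a prime $g$ of $\overline k[t^{\Gamma'}]$ ramifies in $\overline k(t^{\Gamma'},\theta)$. When $\Gamma'$ is enlarged, $g$ remains squarefree and all its prime factors ramify.

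Evaluating the rational function $\theta$ at a suitable small point, and conjugating, we find a small point $\zeta$ with $\theta\in E(\zeta)$. The primes that ramify in this field divide the product of the leading coefficients and discriminants of the primitive minimal polynomials of the $\zeta_i$. That product has width $O(\eta)$ and is divisible by $g$. This is impossible for large $j$.

Thus $\theta$ generates an unramified cover of a torus, and so $\theta\in\overline k(t^\R)$. By Galois theory, $E(\theta)=k'(t^\R)$ for a finite extension $k'$ of $k$ inside $\sK$. Hence $k'=k$.

(e) Give $E(z)$ the Gauss valuation $P(z)\mapsto\nu(P)$. Its value group is $\R$ and its residue characteristic is $0$, so every finite extension of its completion is unramified. The valuation ring of such an extension is generated by a root of a monic polynomial whose derivative at that root is a unit. It is therefore preserved by each $\partial/\partial z_i$. As these derivations kill the powers of $t$, they do not decrease any extension of the Gauss valuation.

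Assume that $\theta\ne0$, and let $\sum_{i=0}^np_i(z)X^i$ be an irreducible equation for $\partial^I\theta/\theta$. We have just shown that $\nu(p_i)\ge\nu(p_n)$ for all $i$. The degree of the locus of $(x,\theta)$ is independent of $j$. By implicit differentiation and elimination, the degrees of the $p_i$ are therefore bounded. So (a) gives $\nu(p_i(z)/p_n(z))\ge-O(\eta)$, and hence $\nu(\partial^I\theta/\theta)\ge-O(\eta)$.
\end{proof}

\subsection{Linearisation}

Let $w$ be an echelon matrix for $W$ and write $Y=wy^0$. The column $y^0$ consists of $m$ coordinates of $Y$ that are linearly independent over $E$.

\begin{proposition}\label{prop:linear}
Suppose that $\|\alpha\|\le c$, and that $g\in E^m$ is a row with $\nu(g)\ge-c$. There is a constant $c_1$, depending only on $\varphi,\tau,K,\beta$, such that if
\[ \nu(\alpha-gy^0)\ge M\ge c_1d^2, \]
then $\alpha=by^0$ for a row $b$ over $\sK(\alpha)$ that is algebraic over $E$. Moreover, if $e$ is the degree of $b$ over $E$, then
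\[ e\le cd,\qquad e\,h(b)\le cd,\qquad\nu(b-g)\ge M-c . \]
\end{proposition}
\begin{proof}
We take $j$ so large that all terms $O(\eta)$ below are less than $1$. Let $y$ consist of $m$ linearly independent coordinates of $x$. Then $x=w_jy$ for an echelon matrix $w_j$ of height $O(\eta)$. So $y^0=Gy$, where $G$ is an invertible submatrix of $C_jw_j$, and $h(G)\le c$. Put $g'=gG$ and $\theta=g'y=gy^0$.

\emph{Step 1: an equation for $\alpha$.}
Let $D=c_2d$, where $c_2$ is a large integer constant. Let $N_i$ be the dimension of the $E$-span of the monomials in $y$ of degree at most $i$. It is independent of $j$ and eventually polynomial in $i$. Choose $i$ with $N_{i+D}\le2N_i$.

Take a basis of monomials in degree at most $i$. In degree at most $i+D$, take a basis of monomials whose determinant, with respect to any fixed basis, has least valuation. By Cramer's rule, every monomial of degree at most $i+D$ has coordinates of non-negative valuation in this second basis. Hence the products of the first basis with $1,\theta,\dots,\theta^D$ have coordinates of valuation at least $-cD$.

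Apply Lemma~\ref{lem:siegel} with $(D+1)N_i$ unknowns of length $D$ and $N_{i+D}$ conditions of length $D^2/2$. We obtain a polynomial $R(y,X)\ne0$, of degree at most $i$ in $y$ and at most $D$ in $X$, with exponents of $t$ in $[0,D)$, such that
\[ \nu(R(y,\theta))\ge D^2/2-cD-O(\eta). \]
If $M\ge D^2$, the same bound holds for $R(y,\alpha)$. On the other hand, $\|R(y,\alpha)\|\le cD+O(\eta)$. For $c_2$ large,~\eqref{eq:L} forces $R(y,\alpha)=0$.

So $\alpha$ is algebraic over $E(x)$, and it is a simple root of some derivative $R_1$ of $R$ with respect to $X$. For $|I|\le m$, implicit differentiation expresses $\partial^I\alpha$ as a rational function, of degree bounded in terms of $r$, of the values at $\alpha$ of partial derivatives of $R_1$ in $z$ and $X$. By Lemma~\ref{lem:locus}(b), these values have size at most $cD+O(\eta)$. Therefore
\begin{equation}\label{eq:dalpha}
 \|\partial^I\alpha\|\le cD\qquad(|I|\le m).
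\end{equation}

\emph{Step 2: $\alpha$ is linear in $y$.}
By Lemma~\ref{lem:locus}(d), the field of constants of $E(x)$ is $E$. The entries of $y$ are linearly independent over it, so they have a non-zero generalised Wronskian. That is, there are $I_1,\dots,I_m$ with $|I_q|<m$ such that the columns $\partial^{I_q}y$ form an invertible matrix. This matrix and its inverse have size $O(\eta)$. Define a row $b'$ by
\begin{equation}\label{eq:defb}
 b'\,\partial^{I_q}y=\partial^{I_q}\alpha\qquad(q=1,\dots,m).
\end{equation}
Lemma~\ref{lem:locus}(e), applied to $\alpha-\theta$, gives $\nu(b'-g')\ge M-O(\eta)$. For $|I|\le m$, the element
\[ \partial^I\alpha-b'\,\partial^Iy=\partial^I(\alpha-\theta)-(b'-g')\,\partial^Iy \]
thus has valuation at least $M-O(\eta)$. By~\eqref{eq:dalpha} its size is at most $cD$. If $c_1$ is large, it vanishes by~\eqref{eq:L}.

The case $I=0$ gives $\alpha=b'y$. Differentiating~\eqref{eq:defb} and using the other cases gives $\partial b'/\partial z_i=0$ for all $i$. Hence $b'$ is algebraic over $E$.

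\emph{Step 3: degree and height.}
Let $b'_1,\dots,b'_e$ be the conjugates of $b'$ over $E$. By Lemma~\ref{lem:locus}(d), $E(x)$ is linearly disjoint from the algebraic closure of $E$. So the $b'_qy$ are the distinct conjugates of $\alpha$ over $E(x)$, and the monic polynomial $\prod_q(X-b'_qy)$ divides $R(y,X)$ in $E[y][X]$. In particular $e\le D$.

Specialise $y$ to the corresponding coordinates $\zeta$ of a small point with $R(\zeta,X)\ne0$. This polynomial has height at most $D+O(\eta)$, so $\sum_qh(b'_q\zeta)\le D+O(\eta)$. By density we can do this for $m$ linearly independent vectors $\zeta$. Solving for the $b'_q$ gives
\[ e\,h(b')=\sum_qh(b'_q)\le mD+O(\eta). \]
The row $b=b'G^{-1}$ has all the stated properties.
\end{proof}

\section{Transcendence Measures for Morphic Words}

We can now combine the two preceding sections.

\begin{theorem}\label{thm:main}
Let $\boldsymbol u$ be a word over a number field $K\subset\mathbb C$ that is generated by a morphism of exponential growth, and let $\beta\in K$ satisfy $|\beta|>1$. Then $\xi=\sum_{n\ge0}u_n\beta^{-n}$ either lies in $K$ or is an $S$-number.
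\end{theorem}
\begin{proof}
Assume that $\xi\notin K$, and let $c_3$ be a large constant. Suppose that for some $d$ there are algebraic numbers $\xi_i$ of degree $d$ and reals $h_i\ge h_W(\xi_i)$, with $h_i\to\infty$, such that
\begin{equation}\label{eq:good}
 |\xi-\xi_i|\le\exp(-c_3d^2h_i).
\end{equation}
Let $n_i$ be least with $l_0(n_i)\ge h_i$, and put $\alpha_i=\xi_i-Y_0(n_i)$. Form the limit field for these data. Then $\|\alpha\|\le c$, and $\nu(\xi-Y_0-\alpha)\ge M$, where $M:=c_3d^2/(\lambda\log|\beta|)$.

By~\eqref{eq:system}, a sufficiently long truncation $g\in E^m$ of $fw$ satisfies
\[ \nu(fw-g)\ge M,\qquad\nu(\alpha-gy^0)\ge M . \]
The subspace $W$ is flat by Lemma~\ref{lem:locus}(c), so $h(w)\le c$ and $\nu(g)\ge-c$. For $c_3$ large, Proposition~\ref{prop:linear} provides a row $b$ of degree $e$ over $E$. Embed $E(b)$ in the Hahn field compatibly with $\nu$. Theorem~\ref{thm:zero} then gives
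\[ M-c\le\nu(fw-b)\le c\,e\,\bigl(e\,h(b)+e\bigr)\le c\,d^2 . \]
This is false once $c_3$ exceeds a bound that does not depend on $d$.

So~\eqref{eq:good} is impossible. Taking $\xi_i=\xi$ shows that $\xi$ is not algebraic. By Northcott's theorem,~\eqref{eq:measure} holds with the constant $c_3$. Hence $\xi$ is an $S$-number.
\end{proof}

\begin{corollary}
Let $b\ge2$ be an integer. Every irrational real number whose base-$b$ expansion is generated by a morphism of exponential growth is an $S$-number.
\end{corollary}

Algebraically dependent transcendental numbers lie in the same Mahler class~\cite[Chapter 3]{Bug}, so we also obtain the following.

\begin{corollary}
In Theorem~\ref{thm:main}, if $\xi\notin K$, then $\xi$ is algebraically independent of every $T$-number and of every $U$-number. In particular, it is algebraically independent of every Liouville number.
\end{corollary}

\section{Conclusion}

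For morphisms of exponential growth, neither the spectrum of the morphism nor the arithmetic of the base affects the Mahler class of a transcendental value. Three questions are left open. First, our argument does not bound the finitely many exceptions in~\eqref{eq:measure}, and an effective version would be of interest. Second, exponential growth is used throughout, so we prove nothing about morphisms of polynomial growth. There even the transcendence of $\sum_n2^{-n^3}$ is unknown. Third, one may ask whether an irrational number whose expansion has linear factor complexity is always a Liouville number or an $S$-number. The obstacle to extending our method is Lemma~\ref{lem:periodic}, which relies on the same morphism being applied at every scale.

\end{document}
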